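\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bF}{\mathbf F}
\newcommand{\se}{\mathsf e}
\allowdisplaybreaks

\begin{document}
\title{Uniform boundedness of global solutions\\ of supercritical heat equations\\ in three-dimensional domains without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The equation $\partial_tu=\Delta u+f(u)$, with $f(u)=e^u$ or $f(u)=u^p$ $(p>5)$, is studied in a bounded domain of $\R^3$ under a constant Dirichlet condition. We prove that in a generic domain every global solution is uniformly bounded, for every boundary value. Neither symmetry nor convexity is assumed, and the boundary values at which singular steady states exist are included. In an arbitrary domain, an unbounded global solution can exist only if the linearization at a singular steady state has an eigenfunction satisfying an overdetermined condition. The intersection number of the radial theory is replaced by a frequency function, whose decrease is caused by the oscillation near the singular points.
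\end{abstract}

\section{Introduction}

This paper deals with the long-time behavior of solutions of
\begin{equation}\label{eq:1.1}
\begin{cases}
\partial_tu=\Delta u+f(u), & x\in\Omega,\ t>0,\\
u=k, & x\in\partial\Omega,\ t>0,\\
u(x,0)=u_0(x), & x\in\Omega,
\end{cases}
\end{equation}
where $\Omega\subset\R^N$ is a bounded domain, $k$ is a constant and $u_0\in L^\infty(\Omega)$. For superlinear $f$, some solutions blow up in finite time and others exist for all $t>0$. We ask whether every global solution satisfies
\begin{equation}\label{eq:1.2}
\limsup_{t\to\infty}\|u(\cdot,t)\|_{L^\infty(\Omega)}<\infty.
\end{equation}

\subsection{Known results and motivation}

For subcritical nonlinear terms the answer is affirmative in every domain \cite{CL,Fila,NST}. It can be negative for the Sobolev critical power \cite{GV}. It can also be negative for $e^u$ with $N\ge10$ and for powers beyond the Joseph--Lundgren exponent \cite{DGL,LT}.

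In the intermediate range, which for $N=3$ contains $e^u$ and all powers $p>5$, \eqref{eq:1.2} is known for radially symmetric solutions in a ball \cite{CFG,FPo,GV}. Fujishima and Kan \cite{FK} extended this to a large class of nonlinear terms without scale invariance, and also excluded type II blow-up. These proofs count the intersections of the solution with a singular steady state, so they depend on radial symmetry.

For non-radial solutions, \eqref{eq:1.2} was proved in \cite{BS,CDZ,So2} when $f(u)=u^p$, $k=0$ and $\Omega$ is convex. In that case zero is the only steady state. The case of non-convex domains is recorded as open in \cite[Remark~3.2\,(iv)]{So2} and again in \cite{QS}. For $f(u)=e^u$ and $N\ge3$, we know of no result covering all non-radial global solutions and all $k$.

The main obstacle is the presence of singular steady states. In a ball, such a state is the limit of classical steady states with bounded energy \cite{JL}, and singular steady states persist under perturbation of the ball \cite{DD,Re}. Hence \eqref{eq:1.2} cannot be deduced from a priori bounds for the elliptic problem. One has to show that a smooth trajectory cannot approach a singular steady state, although smooth steady states can. Our aim is to do this in dimension three without intersection numbers.

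\subsection{Main results}

We work under the following conditions.
\begin{itemize}
\item[(A1)] $\Omega\subset\R^3$ is a bounded connected domain of class $C^3$.
\item[(A2)] Either $f(u)=e^u$ and $k\in\R$ (the \emph{exponential case}), or $f(u)=u^p$ with $p>5$, $k\ge0$ and $u_0\ge0$ (the \emph{power case}).
\end{itemize}
After a shift or a dilation of $u$, these include the equations $\partial_tu=\Delta u+\lambda e^u$ and $\partial_tu=\Delta u+\lambda(1+u)^p$ with zero boundary value, for all $\lambda>0$.

Fix a smooth bounded connected domain $\Omega_0\subset\R^3$ and an integer $j_0\ge3$. Let $\mathcal D$ be the open set of embeddings in $C^{j_0}(\overline{\Omega_0};\R^3)$. A property is said to hold for \emph{generic} $\Omega$ if it holds for $\Omega=\Phi(\Omega_0)$ whenever $\Phi$ belongs to some countable intersection of open dense subsets of $\mathcal D$.

\begin{theorem}\label{thm:1}
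Let $f(u)=e^u$, or $f(u)=u^p$ with $p>5$. For generic $\Omega\subset\R^3$ the following is true: for all $k$ and $u_0$ as in \textup{(A2)}, if the solution of \eqref{eq:1.1} is global, then it satisfies \eqref{eq:1.2}.
\end{theorem}

The second result applies to every domain. In the exponential and power cases respectively, put
\[
m=0,\quad U^*(x)=\log\frac2{|x|^2};\qquad\quad
m=\frac2{p-1},\quad U^*(x)=[m(1-m)]^{\frac1{p-1}}|x|^{-m}.
\]
By a \emph{singular steady state} we mean a solution $u^*$ of $\Delta u^*+f(u^*)=0$ in $\Omega\setminus S$, $u^*=k$ on $\partial\Omega$, where $S\subset\Omega$ is finite and non-empty, such that
\[
u^*(x)=U^*(x-a)+O(|x-a|^{1/2})\quad\text{near each }a\in S.
\]
We write $L=\Delta+f'(u^*)$. We call $u^*$ \emph{degenerate} if there are $\mu\ge0$, $\psi\not\equiv0$ and $\xi_a\in\R^3$ with
\begin{equation}\label{eq:1.3}
\begin{cases}
L\psi+\mu\psi=0\ \text{ in }\Omega\setminus S,\qquad \psi=0\ \text{ on }\partial\Omega,\\
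\psi=\xi_a\cdot\nabla u^*+O(|x-a|^{1/2})\ \text{ near each }a\in S.
\end{cases}
\end{equation}
This problem is overdetermined. Near $a$, the radial part of a solution of $L\psi+\mu\psi=0$ behaves like $\operatorname{Re}(Z_a|x-a|^{-1/2+i\omega})$, with $Z_a\in\mathbb C$ and a constant $\omega>0$. A self-adjoint boundary condition imposes one real condition on $Z_a$, whereas \eqref{eq:1.3} requires $Z_a=0$.

\begin{theorem}\label{thm:2}
Assume \textup{(A1)} and \textup{(A2)}. If a global solution $u$ of \eqref{eq:1.1} violates \eqref{eq:1.2}, then $u(\cdot,t_n)$ converges in $L^2(\Omega)$ to a degenerate singular steady state for some sequence $t_n\to\infty$.
\end{theorem}

\begin{remark}\upshape
(i) Theorem~\ref{thm:1} does not follow from an absence of singular steady states. Every domain close to a ball has one for some $k$ (Remark~\ref{rem:ball}).

(ii) We do not prove \eqref{eq:1.2} in all domains. For example, if $\Omega$ is a ball centered at the origin and $k=U^*|_{\partial\Omega}$, then $U^*$ is degenerate because of its non-radial modes. The non-radial problem remains open there. We also do not treat $N\ge4$, the general nonlinear terms of \cite{FK}, or blow-up rates.
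\end{remark}

The idea of the proofs is as follows. Let $E$ be the energy. If $u$ is smooth and close to $u^*$, then the core of $u$ near $a\in S$ produces a term $\operatorname{Re}(Z_a|x-a|^{-1/2+i\omega})$ in $u-u^*$. We show that, up to higher order terms,
\[
2\bigl(E(u)-E(u^*)\bigr)=-\int_\Omega(u-u^*)\,\partial_tu-c_*\sum_{a\in S}|Z_a|^2,\qquad c_*>0.
\]
The last term would be absent at a classical steady state. Because of its sign, the frequency $(E(u)-E(u^*))/\|u-u^*\|_{L^2}^2$ decreases at a definite rate, unless $u-u^*$ is asymptotically a solution of \eqref{eq:1.3}. Since the frequency is non-negative, this gives Theorem~\ref{thm:2}. We then remove the solutions of \eqref{eq:1.3}, for all $k$ at once, by a second-order perturbation of the domain.

Several tools are borrowed. Frequency functions for evolution equations go back to Agmon and Nirenberg \cite{AN}. The convergence argument and the use of a non-concentration estimate follow Simon \cite{Si1,Si2}. Perturbation of the domain is used as in \cite{ST}, and the use of rapidly oscillating deformations is due to Henry \cite{He}. The compactness results of Section~\ref{sec:4} are auxiliary. They rest on the monotonicity formula of Pacard \cite{Pa} and on the estimates on spheres of \cite{SZ,So1}. Closely related results for exact stationary solutions in the exponential case are in \cite{DH,FWWW}.

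Section~\ref{sec:2} derives the theorems from three propositions. Section~\ref{sec:3} collects known facts. The propositions are proved in Sections~\ref{sec:4}, \ref{sec:5} and~\ref{sec:6}.

\section{Proofs of Theorems~\ref{thm:1} and \ref{thm:2}}\label{sec:2}

We write $\|\cdot\|$ for the norm of $L^2(\Omega)$. Let $G(u)=e^u$ or $G(u)=u^{p+1}/(p+1)$, and set
\[
\se(u)=\tfrac12|\nabla u|^2-G(u),\qquad E(u)=\int_\Omega\se(u),\qquad h[u]=-\Delta u-f(u).
\]
Let $\cA_M$ be the set of $u\in H^2(\Omega)$, non-negative in the power case, such that $u=k$ on $\partial\Omega$, $\|\nabla u\|\le M$ and $\|h[u]\|\le1$. Elements of $\cA_M$ are bounded, since $N=3$.

\begin{proposition}\label{prop:1}
Let $u_n\in\cA_M$ and $\|h[u_n]\|\to0$. Then a subsequence either is bounded in $L^\infty(\Omega)$, or converges to a singular steady state in $L^2(\Omega)$ and locally uniformly on $\overline\Omega\setminus S$.
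\end{proposition}

\begin{proposition}\label{prop:2}
Let $u^*$ be a singular steady state and $M>0$. There are $\delta_0,C>0$ and $\theta\in(0,1/2)$ such that to each $u\in\cA_M$ with $\delta:=\|u-u^*\|+\|h[u]\|\le\delta_0$ one can assign a number $\cZ[u]\in[0,C\delta^2]$ with the following properties.
\begin{itemize}
\item[\rm(i)] $\displaystyle\Bigl|2(E(u)-E(u^*))-\int_\Omega(u-u^*)h[u]+\cZ[u]\Bigr|\le C\delta^{2+2\theta}$.
\item[\rm(ii)] Suppose that along some sequence $\delta\to0$, $\cZ[u]=o(\delta^2)$ and $\|h[u]-\mu(u-u^*)\|=o(\delta)$ for some $\mu\ge0$. Then $u^*$ is degenerate.
\end{itemize}
\end{proposition}

\begin{proposition}\label{prop:3}
For generic $\Omega$, no singular steady state is degenerate, for any $k$ as in \textup{(A2)}.
\end{proposition}

We also need an elementary lemma. Note that $h[u(t)]=-\partial_tu$ for a solution of \eqref{eq:1.1}.

\begin{lemma}\label{lem:2.1}
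Let $u$ be a global solution. There is $M$ such that $u(t)\in\cA_M$ whenever $t\ge1$ and $\|\partial_tu(t)\|\le1$. If \eqref{eq:1.2} fails, there are $t_n\to\infty$ with $\|\partial_tu(t_n)\|\to0$ and $\|u(t_n)\|_{L^\infty}\to\infty$.
\end{lemma}

\begin{proof}
The function $z=u-k$ is bounded below, so for some $c_0>0$,
\[
\int_\Omega z\,\partial_tz=-2E(u)+\int_\Omega(zf(u)-2G(u))\ge-2E(u)+c_0\int_\Omega(|z|^3+G(u))-C.
\]
Also $\frac d{dt}E(u)=-\|\partial_tu\|^2$. If $\|\partial_tu\|\le1$, the inequality bounds $\int G(u)$, and hence $\|\nabla u\|$. If $E(u(t))$ were unbounded below, it would force $\|z\|$ to blow up in finite time. Therefore $\int_1^\infty\|\partial_tu\|^2dt<\infty$.

Suppose that no sequence $t_n$ as stated exists. Then there are $\varepsilon$ and $K>|k|$ such that $u(t)\le K$ for all large $t$ with $\|\partial_tu(t)\|\le\varepsilon$. By comparison with $y'=f(y)$, we have $u\le K+1$ on $[t,t+t_0]$ for such $t$, with a fixed $t_0>0$. Every sufficiently late interval of length $t_0$ contains such a time, so \eqref{eq:1.2} holds.
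\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
By Lemma~\ref{lem:2.1} and Proposition~\ref{prop:1}, there are $t_n\to\infty$ and a singular steady state $u^*$ with $\|u(t_n)-u^*\|+\|\partial_tu(t_n)\|\to0$. Suppose that $u^*$ is not degenerate. Put
\[
H=\|u-u^*\|^2,\quad D=\|\partial_tu\|^2,\quad Q=-\int_\Omega(u-u^*)\partial_tu,\quad \cE=E(u)-E(u^*).
\]
Then $H'=-2Q$, $\cE'=-D$ and $Q^2\le HD$. Moreover $H>0$, because $u(t)$ is bounded and $u^*$ is not. When $H+D$ is small, Proposition~\ref{prop:2} gives
\begin{equation}\label{eq:2.1}
Q=2\cE+\cZ+O\bigl((H+D)^{1+\theta}\bigr),\qquad 0\le\cZ\le C(H+D).
\end{equation}
In particular $\cE(t_n)\to0$, so that $\cE\ge0$.

\emph{Step 1: convergence.} We claim that there are $\varepsilon,C>0$ such that $H+\cE\le CD$ whenever $t\ge1$ and $H\le\varepsilon$. This is clear if $D\ge\varepsilon$. Otherwise \eqref{eq:2.1} gives $\cE\le C(H+D)$, and it suffices to show $H\le CD$. If this failed for all $\varepsilon$ and $C$, there would be times with $H\to0$ and $D=o(H)$. At these times $Q=o(H)$, so \eqref{eq:2.1} and $\cE\ge0$ give $\cZ=o(H)$. This contradicts Proposition~\ref{prop:2}\,(ii) with $\mu=0$.

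As long as $H\le\varepsilon$, we thus have $D>0$, hence $\cE>0$, and $-(\sqrt\cE)'\ge\sqrt D/C$. Consequently $\|u(t)-u(t_n)\|\le C\sqrt{\cE(t_n)}$. Taking $n$ large, we see that $u$ never leaves this region and that $H(t)\to0$. For all large $t$,
\begin{equation}\label{eq:2.2}
0<\cE\le CD,\qquad 2\cE\le Q+CD^{1+\theta}.
\end{equation}
The last inequality follows from \eqref{eq:2.1} if $D$ is small, and is obvious otherwise.

\emph{Step 2: the frequency $\cN=\cE/H$ is bounded.} We have
\begin{equation}\label{eq:2.3}
\cN'=-\frac DH+\frac{2\cE Q}{H^2}\le-\frac DH+2\cN\sqrt{\frac DH}.
\end{equation}
So $\cN'\le0$ if $Q\le0$ or $D\ge4\cN^2H$. In the remaining case, \eqref{eq:2.2} yields
\[
\cN'\le CD^{1+\theta}QH^{-2}\le CD^\theta(D/H)^{3/2}\le C\cN^3(\cN\cE)^\theta.
\]
Thus $\cN'\le C(1+\cN)^4\cE^\theta$ in all cases. Since $\cE'\le-\cE/C$, integration gives
\[
(1+\cN(t'))^{-3}\ge(1+\cN(t))^{-3}-C\cE(t)^\theta\qquad(t'\ge t).
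\]
Hence $\cN$ is bounded, provided that $\cN\le\cE^{-\theta/4}$ at arbitrarily large times. If this proviso fails, then $H\le\cE^{1+\theta/4}$ for all large $t$. By \eqref{eq:2.2} and $Q\le\sqrt{HD}$, we then get $D\ge\cE^{1-\theta/4}/C$. This makes $\cE$ vanish in finite time, contrary to \eqref{eq:2.2}.

\emph{Step 3: conclusion.} Since $\cN\ge0$, there are times tending to infinity along which $\liminf\cN'\ge0$. Along them $D=O(H)$ by \eqref{eq:2.3}. So \eqref{eq:2.1} gives $Q-2\cE=\cZ+o(H)$ and $Q\ge\cZ+o(H)$. Therefore
\[
\cN'=-\frac{DH-Q^2}{H^2}-\frac{(Q-2\cE)Q}{H^2}
\le-\frac1H\Bigl\|h[u]-\frac QH(u-u^*)\Bigr\|^2-\frac{\cZ^2}{H^2}+o(1).
\]
The first two terms on the right must tend to zero, and $Q/H\to\mu\ge0$ along a subsequence. By Proposition~\ref{prop:2}\,(ii), $u^*$ is degenerate, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Combine Theorem~\ref{thm:2} with Proposition~\ref{prop:3}.
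\end{proof}

\section{Known facts}\label{sec:3}

From now on,
\[
\gamma=\tfrac12-m\in(0,\tfrac12],\qquad c=2-m-m^2\in(\tfrac54,2],\qquad\omega=\sqrt{c-\tfrac14},\qquad\tau=\tfrac{31}{20}.
\]
Then $f'(U^*)=c|x|^{-2}$. In the exponential and power cases respectively, we set
\begin{align*}
T_{x,r}u(y)&=u(x+ry)+2\log r,&\Lambda u&=y\cdot\nabla u+2;\\
T_{x,r}u(y)&=r^mu(x+ry),&\Lambda u&=y\cdot\nabla u+mu.
\end{align*}
The $L^2$ norm of $h[T_{x,r}u]$ equals $r^{m+1/2}\|h[u]\|$. We write $\Lambda_0v=y\cdot\nabla v+mv$, and
\[
[v]_r=\|v(r\,\cdot)\|_{H^2(\{2/3<|y|<3/2\})}.
\]

\subsection{Integral identities}

Let $u\in H^2(B_r)$ and $h=h[u]$. Multiplying by $\Lambda u$ and by $\nabla u$, we obtain the Pohozaev identities
\begin{gather}
2\gamma\int_{B_r}\se(u)=P_r(u)-\int_{B_r}h\Lambda u,\qquad P_r(u):=\int_{\partial B_r}\bigl(r\se(u)-u_r\Lambda u\bigr),\label{eq:3.1}\\
\bF_r(u):=\int_{\partial B_r}\Bigl(\se(u)\frac yr-u_r\nabla u\Bigr)=\int_{B_r}h\nabla u.\label{eq:3.2}
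\end{gather}
Define $\Theta(r)=\int_{B_1}\se(w)+\int_{\partial B_1}b(w)$ with $w=T_{0,r}u$, where $b(w)=2w$ in the exponential case and $b(w)=mw^2/2$ in the power case. Then \eqref{eq:3.1} gives the monotonicity formula (cf.\ \cite{Pa})
\begin{equation}\label{eq:3.3}
\Theta'(r)=r^{2m-3}\int_{\partial B_r}(\Lambda u)^2+r^{2m-2}\int_{B_r}h\Lambda u.
\end{equation}
Put $W_r(v,z)=\int_{\partial B_r}(vz_r-v_rz)$. If $U$ is a solution near $\partial B_r$, integration by parts on the sphere shows that the derivatives of $\bF_r$ and $P_r$ at $U$ are
\begin{equation}\label{eq:3.4}
\bF_r'(U)v=W_r(v,\nabla U),\qquad P_r'(U)v=W_r(v,\Lambda U)+2\gamma\int_{\partial B_r}U_rv.
\end{equation}

We also use the standard iteration lemma \cite[Chapter~V, Lemma~3.1]{Gi}: if $I\ge0$ is bounded on $[s_0,s_1]$ and $I(s)\le\frac12I(s')+K(s'-s)^{-q}$ for $s<s'$, then $I(s_0)\le C_qK(s_1-s_0)^{-q}$.

\subsection{Homogeneous solutions}

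\begin{lemma}\label{lem:3.1}
Let $W$ be a smooth solution of $\Delta W+f(W)=0$ in $\R^3\setminus\{0\}$, positive in the power case, with $\Lambda W=0$ and $\bF_1(W)=0$. Then $W=U^*$.
\end{lemma}

\begin{proof}
In the power case, $W=|y|^{-m}\phi$ with $-\Delta_{S^2}\phi+m(1-m)\phi=\phi^p$. By \cite[Theorem~6.1]{BVV}, positive solutions of $-\Delta_{S^2}\phi+\lambda\phi=\phi^p$ are constant if $0<(p-1)\lambda<2$. Here $(p-1)m(1-m)=2-2m<2$.

In the exponential case, $W=-2\log|y|+\phi$ with $-\Delta_{S^2}\phi+2=e^\phi$. By the classification in \cite{ChL}, $e^{\phi(\sigma)}=2(1-b^2)(1-b\,\sigma\cdot\sigma_0)^{-2}$ for some $b\in[0,1)$ and $\sigma_0\in S^2$. Using $\int\nabla\phi=2\int\phi\,\sigma=\int e^\phi\sigma$, we find
\[
\bF_1(W)\cdot\sigma_0=\int_{S^2}\bigl(\tfrac12|\nabla\phi|^2+e^\phi\bigr)\sigma\cdot\sigma_0=4\pi\int_{-1}^1\frac{1+bt}{1-bt}\,t\,dt.
\]
This vanishes only for $b=0$.
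\end{proof}

\subsection{The linearized operator}

Let $L_0=\Delta+c|x|^{-2}$. For a spherical harmonic $Y_\ell$ of degree $\ell$, the function $|x|^\alpha Y_\ell$ solves $L_0v=0$ if and only if $\alpha(\alpha+1)=\ell(\ell+1)-c$. The roots are
\begin{equation}\label{eq:3.5}
-\tfrac12\pm i\omega\ \ (\ell=0),\qquad m,\ -1-m\ \ (\ell=1),\qquad\alpha>\tau\ \text{ or }\ \alpha<-1-\tau\ \ (\ell\ge2).
\end{equation}
For $Z\in\mathbb C$ and $\xi,\eta\in\R^3$, the solutions with $\ell\le1$ are
\[
v_Z=\operatorname{Re}(Z|x|^{-1/2+i\omega}),\qquad v_\xi=\xi\cdot\nabla U^*,\qquad v_\eta=|x|^{m-1}\eta\cdot x.
\]
A direct computation gives, with a constant $c_1>0$,
\begin{equation}\label{eq:3.6}
W_r(v_Z+v_\xi+v_\eta,\nabla U^*)=c_1\eta.
\end{equation}

Given a set $S$ of $n$ points, let $\varrho=\operatorname{dist}(\cdot,S)$, and let $\cX$ be the space of $v\in H^2(\Omega)$ with $\varrho^{-1}\nabla v$, $\varrho^{-2}v\in L^2$. Its elements satisfy $|v|\le C\varrho^{1/2}\|v\|_{\cX}$. Let $\cX_0$ and $\cX_c$ be the subspaces with zero and with constant boundary values. The next lemma is a special case of Kondrat'ev's theory \cite{Ko}; we recall the argument.

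\begin{lemma}\label{lem:3.2}
\begin{itemize}
\item[\rm(i)] For $g\in L^2(\R^3)$ there is a unique solution of $L_0v=g$ with $D^2v$, $|x|^{-1}\nabla v$, $|x|^{-2}v\in L^2(\R^3)$. The norms of these functions are at most $C\|g\|_{L^2}$.
\item[\rm(ii)] If $v$ and $L_0v$ are square integrable in a punctured ball, then near $0$, $v$ is the sum of a function $v_Z+v_\xi+v_\eta$ and a function with the integrability in \textup{(i)}.
\item[\rm(iii)] For a singular steady state, $L:\cX_0\to L^2(\Omega)$ is Fredholm of index $-4n$.
\end{itemize}
\end{lemma}

\begin{proof}
No root in \eqref{eq:3.5} has real part $1/2$, so (i) follows by the Fourier transform in $\log|x|$. For (ii), subtract the solution given by (i) and expand the remainder in spherical harmonics.

For (iii), note that $L$ differs from $L_1=\Delta+c\varrho^{-2}$ by a compact operator. By (i), $\|v\|_{\cX}\le C(\|L_1v\|+\|v\|)$ on $\cX_0$. So $L_1$ is a closed symmetric operator in $L^2$ with closed range and finite-dimensional kernel. By (ii), the domain of its adjoint is $\cX_0$ plus a space of dimension $8n$. Hence $-\operatorname{ind}L_1=\operatorname{ind}L_1^*=\operatorname{ind}L_1+8n$.
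\end{proof}

\subsection{Transversality}

We use the Sard--Smale theorem \cite{Sm} in the following form (see \cite{He,ST}). Let $\cG(\Phi,y)$ be a $C^1$ map between separable Banach spaces, and let $\Sigma$ be a set of zeros of $\cG$. Suppose that at each point of $\Sigma$, $D\cG$ is onto and $D_y\cG$ is Fredholm of index at most $0$. Then for $\Phi$ outside a meager set, $D_y\cG$ is onto at every $(\Phi,y)\in\Sigma$.

\section{Proof of Proposition~\ref{prop:1}}\label{sec:4}

In this section constants depend only on $\Omega$, $f$, $k$ and $M$. Let $u\in\cA_M$ and $h=h[u]$. Since $f\ge0$, we have $u\ge k-C$. Multiplying by $u-k$, and by $Y\cdot\nabla u$ with $Y$ an extension of the outer normal $\nu$, we obtain
\begin{equation}\label{eq:4.1}
\int_\Omega(1+|u|)f(u)+\int_{\partial\Omega}u_\nu^2\le C.
\end{equation}
Put $d(x)=\min\{1,\operatorname{dist}(x,\partial\Omega)\}$.

\subsection{Bounds for rescaled solutions}

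\begin{lemma}\label{lem:4.1}
There are $r_0>0$, $C>0$ and $A_0$, with $A_0>0$ in the power case, such that the following holds. Let $u\in\cA_M$, $x\in\Omega$, $r\le\min\{r_0,d(x)/9\}$, $w=T_{x,r}u$ and $A=A(x,r)=\fint_{B_1}w$.
\begin{itemize}
\item[\rm(i)] If $A\ge-K$, then $\int_{B_{1/2}}\bigl(|\nabla w|^2+w^2+(1+w^+)f(w)\bigr)\le C_K$.
\item[\rm(ii)] If $A\le A_0$, then $w\le C$ in $B_{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof in the power case]
Put $\bar A=A+r^{m+1/2}$. Testing with a cut-off function gives $\int_{B_{3/4}}w^p\le C\bar A$. Since $w$ is superharmonic up to the term $h[w]$, we have $\bar A\le\fint_{B_{1/2}}w+C$. Jensen's inequality then gives $\bar A\le C$.

Let $I(s)=\int_{B_s}(|\nabla w|^2+w^{p+1})$ for $1/2\le s\le3/4$. We combine \eqref{eq:3.1} with the identity obtained by multiplying by $w$. Since $\gamma>0$,
\[
I(s)\le C\bar A^2+C\int_{\partial B_s}(|\nabla w|^2+w^2).
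\]
Define $t\in(1,2)$ by $1/t=3/4+p/(4p+4)$, and let $s<s'$. Choose a radius in $(s,(s+s')/2)$ at which the surface integral of $|D^2w|^t+|\nabla w|^t+w^t$ does not exceed its mean value. The embedding $W^{1,t}(S^2)\subset L^2(S^2)$, interior $W^{2,t}$ estimates and H\"older's inequality give
\[
I(s)\le C(s'-s)^{-q}\bigl(\bar A^2+\|w^p\|_{L^t(B_{s'})}^2\bigr)\le C(s'-s)^{-q}\bigl(\bar A^2+\bar A^{3/2}I(s')^{\frac p{2p+2}}\bigr)
\]
for some $q$. Note that $1/4<p/(2p+2)<1/2$. By Young's inequality and the iteration lemma, $I(1/2)\le C\bar A^2$. This proves (i), and it gives $\int_{B_{1/2}}w^p\le C\bar A^{2p/(p+1)}$.

Now let $r_j=2^{-j}r$ and $b_j=1+\fint_{B_{r_j}(x)}u$. Then $b_1\le8b_0$, and the last estimate at scale $r_j$ shows that
\[
b_{j+2}\le b_{j+1}+Cb_j(r_j^mb_j)^{\frac{p-1}{p+1}}+Cr_j^{1/2}.
\]
If $A$ and $r$ are small, induction gives $b_j\le10b_0$ for all $j$, so $u(x)\le10b_0$. Applying this to balls of radius $r/2$ centered in $B_{r/2}(x)$, we obtain (ii).
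\end{proof}

\begin{proof}[Proof in the exponential case]
\emph{Step 1: monotonicity up to the boundary.} Take $x$ as the origin, and extend $u$ by $k$ and $h$ by $-e^k$ outside $\Omega$. If the derivation of \eqref{eq:3.3} is carried out in $B_s\cap\Omega$, the right-hand side acquires the term
\[
s^{-2}\int_{\partial\Omega\cap B_s}\bigl(\tfrac12u_\nu^2\,y\cdot\nu+2u_\nu\bigr).
\]
We have $y\cdot\nu\ge-C|y|^2$ on $\partial\Omega$. For $s\le1$, the function $\tilde\Theta=\Theta+s^{-1}\int_{B_s}h\Lambda u$ satisfies $|\tilde\Theta-\Theta|\le C$ and, by \eqref{eq:4.1},
\[
\tilde\Theta'(s)\ge\frac1{2s^3}\int_{\partial B_s}(\Lambda u)^2-\frac s2\int_{\partial B_s}h^2-C-\frac2{s^2}\int_{\partial\Omega\cap B_s}|u_\nu|.
\]
Let $d=d(x)$. The integral of the last term over $(0,1)$ is at most $2\int_{\partial\Omega}|u_\nu|/|y|\le C\sqrt{\log(2/d)}$. On the other hand $\Lambda u=2$ outside $\Omega$, so the integral of the first term over $(d,1)$ is at least $C^{-1}\log(1/d)-C$. Since $\Theta(1)\le C$, we conclude that for every center $x\in\Omega$,
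\begin{equation}\label{eq:4.2}
\Theta(s)+\frac12\int_{B_d\setminus B_s}|y|^{-3}(\Lambda u)^2\le C\qquad(0<s\le d).
\end{equation}

\emph{Step 2: energy.} Assume only that $8r\le d(x)$. Let $I(s)=\int_{B_s}|\nabla w|^2$ and $4\le s<s'\le8$. Testing with a cut-off function gives $\int_{B_s}e^w\le C(s'-s)^{-1}(1+I(s')^{1/2})$. The trace inequality gives $|\fint_{\partial B_s}w-A|\le CI(s')^{1/2}$. Inserting these in \eqref{eq:4.2} and iterating, we get
\begin{equation}\label{eq:4.3}
\|w-A\|_{H^1(B_4)}^2\le C(1+A^-).
\end{equation}
Testing with cut-off functions $\varphi$ and with $\varphi^2w^+$, and using Jensen's inequality to bound $A$ from above, we obtain (i).

\emph{Step 3: if $8r\le d(x)$ and $A=-K$ with $K$ large, then $\int_{B_1}e^w\le CK^{-1/3}$.} By \eqref{eq:4.3} and a test with $\varphi^2(w+K)^+$, we have
\[
\int_{B_1}w^+e^w\le CK,\qquad\int_{B_1\cap\{w<2\}}e^w\le CK^{-1}.
\]
Let $\mathcal M$ be the Hardy--Littlewood maximal function of $|\nabla w|1_{B_4}$, so that $\int\mathcal M^2\le CK$. The set where $e^w\le K^{-4/3}\mathcal M^2$ contributes at most $CK^{-1/3}$.

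Let $y\in B_1$ be a point with $w(y)\ge2$ and $e^{w(y)}>K^{-4/3}\mathcal M(y)^2$. Put $\rho=e^{-w(y)/2}$ and $a(s)=\fint_{\partial B_s(y)}w+2\log s$. Then $\rho\mathcal M(y)\le K^{2/3}$, whence
\[
|a(\rho)|\le C\rho\mathcal M(y)\le CK^{2/3},\qquad\rho^{-1}\int_{B_\rho(y)}e^w\le C(1+\rho\mathcal M(y))\le CK^{2/3}.
\]
So $\Theta(\rho)\ge-CK^{2/3}$ for the function $w$ and the center $y$. Since $sa'(s)$ is the spherical mean of $\Lambda w$, the scale-invariant estimate \eqref{eq:4.2} gives
\[
|a(1)-a(\rho)|^2\le CK^{2/3}\log(1/\rho).
\]
But $a(1)\le-K+C\sqrt K$ by \eqref{eq:4.3}. Hence $w(y)=2\log(1/\rho)\ge K^{4/3}/C$. Such points therefore contribute at most $CK^{-4/3}\int_{B_1}w^+e^w\le CK^{-1/3}$.

\emph{Step 4: proof of} (ii). We have $r\partial_rA=2-\frac12\fint_{B_1}(1-|y|^2)(e^w+h[w])$. By Step 3, this is positive if $r\le r_0$, $8r\le d(x)$ and $-A$ is large. So once $A$ is very negative, it stays so at all smaller radii. Let $A(x,r)=-K$ with $K$ large. By \eqref{eq:4.3}, $A(x',r)\le-K/2$ for $x'\in B_r(x)$. Hence $A(x',s)\le-K/2$ for all such $x'$ and all $s\le r$.

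Let $y_0$ maximize $(1-|y|)^2e^{w(y)}$ on $\overline{B_1}$, and put $\rho=e^{-w(y_0)/2}$. If the maximum exceeds $4$, then $\tilde w=T_{y_0,\rho}w$ satisfies $\tilde w(0)=0$ and $e^{\tilde w}\le4$ in $B_1$. The mean value formula then gives $\fint_{B_1}\tilde w\ge-C$, which is impossible for large $K$. Thus $e^w\le16$ in $B_{1/2}$.
\end{proof}

\begin{lemma}\label{lem:4.2}
The functions in $\cA_M$ are uniformly bounded in a fixed neighborhood of $\partial\Omega$.
\end{lemma}

\begin{proof}
Write $u=k+u_1+u_2$, where $-\Delta u_1=f(u)$, $-\Delta u_2=h$ and $u_1=u_2=0$ on $\partial\Omega$. Then $\|u_2\|_{H^2}\le C$, and $\|\partial_\nu u_1\|_{L^2(\partial\Omega)}\le C$ by \eqref{eq:4.1}. Let $d=d(x)$ be small. The weak Harnack inequality and Hopf's barrier, applied to the non-negative superharmonic function $u_1$, give
\[
\fint_{B_{d/2}(x)}u_1\le Cd\,|\partial_\nu u_1(z)|\quad\text{for all }z\in\partial\Omega\cap B_{2d}(x).
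\]
We square this and integrate over the set of $z$, whose area is comparable to $d^2$. This gives $\fint_{B_{d/2}(x)}|u|\le C$. So Lemma~\ref{lem:4.1}\,(ii) applies with $r=d/9$, and $r^2f(u)\le C(1+|u|)$ in $B_{r/2}(x)$. The local maximum estimate now yields $u(x)\le C$.
\end{proof}

\subsection{Limits of rescaled solutions}

\begin{lemma}\label{lem:4.3}
Let $w$ be a solution in a punctured ball with $w-U^*=o(|x|^{-m})$ and $\bF_r(w)=0$ for small $r$. Then $|\nabla^j(w-U^*)|\le C|x|^{\tau-j}$ near $0$ for $j=0,1,2$. This applies to every singular steady state near each of its singular points.
\end{lemma}

\begin{proof}
The function $v=w-U^*$ solves $\Delta v+Vv=0$ with $|x|^2V\to c$ as $x\to0$. By elliptic estimates it suffices to show that $v=O(|x|^\tau)$. Suppose not. Fix $\alpha\in(-1/2,-m)$, and let $x_j$ maximize $|v(x)|/(j^{-1}|x|^\alpha+|x|^\tau)$ in a fixed small ball. The maxima tend to infinity, so $r_j=|x_j|\to0$.

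The functions $v(r_jy)/|v(x_j)|$ are bounded by $\max\{|y|^\alpha,|y|^\tau\}$. A subsequence converges in $C^1_{\rm loc}(\R^3\setminus\{0\})$ to a non-zero solution of $L_0v=0$ with the same bound. By \eqref{eq:3.5}, the limit is $v_\eta$ with $\eta\ne0$. On the other hand, \eqref{eq:3.4} gives
\[
0=\bF_{r_j}(w)-\bF_{r_j}(U^*)=W_{r_j}(v,\nabla U^*)+O(|v(x_j)|^2).
\]
Dividing by $r_j^{-m}|v(x_j)|$ and using \eqref{eq:3.6}, we obtain $\eta=0$, a contradiction.

For a singular steady state, $\bF_r$ is independent of small $r$, and is $O(r^\gamma)$ by \eqref{eq:3.4}. Hence it vanishes.
\end{proof}

\begin{lemma}\label{lem:4.4}
Let $u_n\in\cA_M$, and suppose that one of the following holds:
\begin{itemize}
\item[\rm(a)] $w_n=u_n$, $\|h[u_n]\|\to0$ and $\mathcal O=\Omega$;
\item[\rm(b)] $w_n=T_{x_0,r_n}u_n$ with $x_0\in\Omega$ and $r_n\to0$, $\mathcal O=\R^3$, and $\liminf_n\fint_{B_R}w_n>-\infty$ for all $R\ge1$.
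\end{itemize}
Then there are a function $w$ and a discrete, relatively closed set $S\subset\mathcal O$ such that a subsequence of $w_n$ converges to $w$ in $L^2_{\rm loc}(\mathcal O)$ and in $H^2_{\rm loc}(\mathcal O\setminus S)$. The limit solves $\Delta w+f(w)=0$, and $w=U^*(\cdot-b)+O(|\cdot-b|^\tau)$ near each $b\in S$.
\end{lemma}

\begin{proof}
By \eqref{eq:4.1} or Lemma~\ref{lem:4.1}\,(i), $w_n$ is bounded in $H^1_{\rm loc}$ and $f(w_n)$ is locally equi-integrable. Also $h[w_n]\to0$ in $L^2$. So a subsequence converges to a weak solution $w$. Lemma~\ref{lem:4.1} passes to $w$, with strict inequalities in its hypotheses.

Let $S$ be the set of points near which $w$ is not bounded above. If $b\notin S$, then $\fint_{B_1}T_{b,s}w<A_0$ for small $s$. So $w_n$ is bounded near $b$ and converges there in $H^2$. By \eqref{eq:3.2}, it follows that $\bF$ vanishes for $w$ on every sphere that avoids $S$ and bounds a ball in $\mathcal O$.

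Let $b\in S$, say $b=0$. Then $\fint_{B_1}T_{0,s}w\ge A_0$ for all small $s$. By Lemma~\ref{lem:4.1}\,(i), the functions $\Theta_n$ associated with $w_n$ satisfy $\limsup_n|\Theta_n(s)|\le C$ for all small $s$. Hence \eqref{eq:3.3} shows that $|y|^{2m-3}(\Lambda w)^2$ is integrable near $0$.

Given $s_j\to0$, a subsequence of $T_{0,s_j}w$ therefore converges weakly in $H^1_{\rm loc}$ to a weak solution $W$ with $\Lambda W=0$ and $\fint_{B_1}W\ge A_0$. The restriction of $W$ to $S^2$ is an $H^1$ solution of one of the equations in the proof of Lemma~\ref{lem:3.1}. It is smooth, by the Sobolev or Trudinger inequality. By Lemma~\ref{lem:4.1}\,(ii), the convergence takes place in $C^1_{\rm loc}(\R^3\setminus\{0\})$. So $\bF_1(W)=0$, and $W=U^*$ by Lemma~\ref{lem:3.1}. As $s_j$ was arbitrary, $0$ is isolated in $S$ and $w-U^*=o(|y|^{-m})$. Lemma~\ref{lem:4.3} completes the proof.
\end{proof}

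\begin{proof}[Proof of Proposition~\ref{prop:1}]
Apply Lemma~\ref{lem:4.4} in case (a). By Lemma~\ref{lem:4.2}, the set $S$ is finite and the convergence is uniform near $\partial\Omega$. If $S$ is empty, the subsequence is bounded. Otherwise its limit is a singular steady state.
\end{proof}

\section{Proof of Proposition~\ref{prop:2}}\label{sec:5}

Fix a singular steady state $u^*$, and put
\[
\kappa=1+\frac\gamma{20},\qquad\beta=-m-\kappa\in(-\tfrac32,-1-m).
\]
For $u\in\cA_M$ we write $v=u-u^*$, $h=h[u]$ and $\delta=\|v\|+\|h\|$. Then
\[
Lv=-h-\mathcal R,\qquad\mathcal R:=f(u)-f(u^*)-f'(u^*)v.
\]
By Proposition~\ref{prop:1}, $v\to0$ locally uniformly on $\overline\Omega\setminus S$ as $\delta\to0$. Linear estimates then show that the $H^2$ norm of $v$ outside any fixed neighborhood of $S$ is $O(\delta)$. When we work near a point of $S$, we take it as the origin, and $r_1$ denotes a fixed small radius.

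\subsection{Some lemmas}

The first lemma uses moving planes, in the spirit of \cite{Zou}.

\begin{lemma}\label{lem:5.1}
Let $w$ be a limit as in Lemma~\ref{lem:4.4}\,\textup{(b)}, with $w=U^*+O(|y|^\beta)$ as $|y|\to\infty$. Then $w=U^*$.
\end{lemma}

\begin{proof}
The singular set $S_w$ of $w$ is finite. Fix a unit vector $\sigma$, and let $\lambda_1$ be the largest of $0$ and the numbers $b\cdot\sigma$ with $b\in S_w$. For $\lambda>0$, let $y^\lambda$ be the reflection of $y$ in the plane $\{y\cdot\sigma=\lambda\}$. Put $z_\lambda(y)=w(y^\lambda)-w(y)$ in $\Sigma_\lambda=\{y\cdot\sigma>\lambda\}$. Since $\beta<-1-m$, $z_\lambda$ is positive far out on the $\sigma$-axis. Moreover $z_\lambda^-=O(|y|^\beta)$, and $-\Delta z_\lambda\ge f'(w)z_\lambda$ by convexity.

Choose $c'\in(c,9/4)$, and $R$ such that $f'(w)\le c'|y|^{-2}$ for $|y|\ge R$. In $\Sigma_\lambda$ we have $|y|\ge|y-\lambda\sigma|$. Hardy's inequality in a half-space, with the pole on the boundary, holds with the constant $9/4$. For $\lambda>\lambda_1$, the function $z_\lambda^-$ vanishes near the reflected singular points, and testing with it gives
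\[
\Bigl(1-\frac{4c'}9\Bigr)\int_{\Sigma_\lambda}|\nabla z_\lambda^-|^2\le C\sup_{\Sigma_\lambda}f'(w)\,\bigl|\{z_\lambda<0\}\cap B_R\bigr|^{2/3}\int_{\Sigma_\lambda}|\nabla z_\lambda^-|^2.
\]
Thus $z_\lambda\ge0$ for $\lambda\ge R$. If $z_\lambda\ge0$, then $z_\lambda$ is superharmonic, hence positive, and the measure above is small for nearby $\lambda$. Consequently $z_\lambda\ge0$ for all $\lambda\ge\lambda_1$.

Suppose that $\lambda_1=b\cdot\sigma>0$ with $b\in S_w$. Then $z_{\lambda_1}$ is positive and superharmonic, and $z_{\lambda_1}=O(|y-b|^\tau)$ with $\tau>1$. This contradicts Hopf's lemma. So $\lambda_1=0$ for every $\sigma$, which shows that $S_w\subset\{0\}$ and that $w$ is radial.

As a function of $s=\log|y|$, $z=|y|^{1/2}(w-U^*)$ solves $z''+(\omega^2+O(e^{-s}))z=0$ and tends to $0$ as $s\to\infty$. By Gronwall's inequality for $z'^2+\omega^2z^2$, it vanishes identically.
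\end{proof}

The next lemma says that $v/\delta$ does not concentrate at the singular points.

\begin{lemma}\label{lem:5.2}
There is $C_1$ such that, if $\delta$ is small,
\[
|v(x)|\le C_1\delta|x|^\beta\quad\text{for}\quad\rho:=C_1\delta^{1/\kappa}\le|x|\le r_1.
\]
\end{lemma}

\begin{proof}
Let $2\varepsilon_*>0$ be the value of $U^*$ on the unit sphere. Let $\rho_*$ be the smallest radius such that $|v|\le\varepsilon_*|x|^{-m}$ for $\rho_*\le|x|\le r_1$. Since $u$ is bounded, $\rho_*>0$, and $\rho_*\to0$ as $\delta\to0$. Let $K$ be the maximum of $|v||x|^{-\beta}$ on this annulus, attained at a point $x_0$ with $|x_0|=s$. Then
\[
Ks^{-\kappa}\le\varepsilon_*\le K\rho_*^{-\kappa}.
\]
So it suffices to prove that $K\le C\delta$. Suppose that $K/\delta\to\infty$ along a sequence with $\delta\to0$. Then $s\to0$.

Assume first that $Ks^{-\kappa}\to0$. Then $\rho_*/s\to0$. The functions $v(sy)/(Ks^\beta)$ are bounded by $|y|^\beta$ on annuli which exhaust $\R^3\setminus\{0\}$. They solve linear equations whose potentials converge to $c|y|^{-2}$ and whose right-hand sides tend to $0$ in $L^2$. A subsequence therefore converges locally uniformly to a non-zero solution of $L_0z=0$ with $|z|\le|y|^\beta$. This is impossible, since no root in \eqref{eq:3.5} has real part $\beta$.

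Otherwise we may assume that $Ks^{-\kappa}$ is bounded away from zero. We have $|T_{0,s}u-T_{0,s}u^*|\le\varepsilon_*|y|^\beta$ for $1\le|y|\le r_1/s$, so Lemma~\ref{lem:4.4}\,(b) applies to $T_{0,s}u$. By Lemma~\ref{lem:5.1} the limit is $U^*$, and hence the convergence is uniform on the unit sphere. But $|T_{0,s}u-T_{0,s}u^*|=Ks^{-\kappa}$ at $x_0/s$, a contradiction.
\end{proof}

\subsection{Expansion of the energy}

\begin{proof}[Proof of Proposition~\ref{prop:2}]
\emph{Step 1: preliminary estimates.} For $\rho\le|x|\le r_1$ we have $|v|\le C|x|^{-m}$, and so $|\mathcal R|\le C|x|^{m-2}v^2$. By Lemma~\ref{lem:4.3},
\[
|\Lambda u^*|\le C|x|^\tau,\qquad|f'(u^*)-c|x|^{-2}|\le C|x|^{\tau+m-2}.
\]
The exponents $\beta+\frac32$ and $m+2\beta+\tau+1$ are both at least $\gamma/2$. We claim that for $2\rho\le s\le r_1/2$,
\begin{equation}\label{eq:5.1}
\begin{gathered}
{[v]_s}\le C\delta s^\beta,\qquad\|\nabla u\|_{L^2(B_s)}\le Cs^\gamma,\\
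\|v\|_{L^2(B_s)}+\|\Lambda_0v\|_{L^2(B_s)}\le C\delta s^{\gamma/2},\qquad\int_{B_s}|\mathcal R\Lambda u^*|\le C\delta^2s^{\gamma/2}.
\end{gathered}
\end{equation}
The first estimate follows from Lemma~\ref{lem:5.2} and interior estimates. The second follows from Lemma~\ref{lem:4.1}\,(i), since the averages of $T_{0,s}u$ are bounded below. For the last two, we sum the first estimate over dyadic annuli outside $B_{2\rho}$. By Lemma~\ref{lem:4.1}\,(i), the contributions of $B_{2\rho}$ are at most $C\rho^{3/2-m}\le C\delta\rho^{\beta+3/2}$ and $C\rho^{\tau+1-m}\le C\delta^2\rho^{m+2\beta+\tau+1}$, respectively.

\emph{Step 2: decomposition of $v$.} Put $r=\delta^{1/12}$, and consider the annulus $\{r^3<|x|<r_1/2\}$. On it,
\[
L_0v=g:=-h-\mathcal R-(f'(u^*)-c|x|^{-2})v.
\]
The $L^2$ norm of $\mathcal R$ there is at most $C\delta^2r^{-9}\le C\delta$. Since $\tau+m-2+\beta>-3/2$, the norm of $g$ is also at most $C\delta$. Extend $g$ by zero, and let $v_1$ be the solution given by Lemma~\ref{lem:3.2}\,(i). Then $[v_1]_s\le C\delta s^{1/2}$ for all $s$.

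In the annulus, $v-v_1$ is annihilated by $L_0$ and is bounded by $C\delta|x|^\beta$. Its part with $\ell\le1$ is $v_Z+v_\xi+v_\eta$, where $|Z|+|\xi|+|\eta|\le C\delta$. By \eqref{eq:3.5} and the maximum principle for each mode, the quadratic mean over $\partial B_s$ of its part with $\ell\ge2$ is at most
\[
C\delta\bigl(s^{3/2}+r^{3\beta}(s/r^3)^{-5/2}\bigr)\le C\delta s^{1/2}\qquad(s\ge r/2).
\]
Therefore $[v-v_Z-v_\xi-v_\eta]_s\le C\delta s^{1/2}$ for $r\le s\le r_1/4$.

Next we estimate $\eta$. By \eqref{eq:3.2} and \eqref{eq:5.1}, $|\bF_r(u)|\le C\delta r^\gamma$, while $\bF_r(u^*)=0$. By \eqref{eq:3.4} and \eqref{eq:3.6},
\[
\bF_r(u)-\bF_r(u^*)=W_r(v,\nabla u^*)+O([v]_r^2)=c_1\eta+O\bigl(\delta r^\gamma+\delta r^{\beta+\tau}+\delta^2r^{2\beta}\bigr).
\]
Since $\beta+\tau\ge\gamma$, we get $|\eta|\le C\delta r^\gamma$. As $\gamma+m=1/2$, it follows that
\begin{equation}\label{eq:5.2}
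[v-v_Z-v_\xi]_s\le C\delta s^{1/2}\qquad(r\le s\le r_1/4).
\end{equation}
We denote by $Z_a$ the number $Z$ obtained at $a\in S$, and define $\cZ[u]=2\pi\omega^2\gamma^{-1}\sum_a|Z_a|^2$.

\emph{Step 3: proof of} (i). To simplify the notation, assume that $S=\{0\}$; in general the terms coming from the balls $B_r(a)$ are added. The cubic remainders below are $O(\delta^3r^{m+1+3\beta})=O(\delta^3r^{-3})$. Outside $B_r$, Taylor's formula and the equations give
\[
\int_{\Omega\setminus B_r}(\se(u)-\se(u^*))=-\int_{\partial B_r}u_r^*v+\frac12\int_{\Omega\setminus B_r}hv-\frac12\int_{\partial B_r}vv_r+O(\delta^3r^{-3}).
\]
Inside $B_r$ we use \eqref{eq:3.1}, which also holds for $u^*$ because $\gamma>0$. We have $\Lambda u=\Lambda u^*+\Lambda_0v$. Since $L\Lambda u^*=0$, Green's formula gives $W_r(v,\Lambda u^*)=\int_{B_r}(h+\mathcal R)\Lambda u^*$. Thus \eqref{eq:3.4} yields
\begin{align*}
2\gamma\int_{B_r}(\se(u)-\se(u^*))={}&2\gamma\int_{\partial B_r}u_r^*v+\int_{\partial B_r}\Bigl[\frac r2\bigl(|\nabla v|^2-f'(u^*)v^2\bigr)-v_r\Lambda_0v\Bigr]\\
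&+\int_{B_r}(\mathcal R\Lambda u^*-h\Lambda_0v)+O(\delta^3r^{-3}).
\end{align*}
The terms linear in $v$ cancel in the sum of the two regions. We use \eqref{eq:5.1}, and replace $f'(u^*)$ by $c|x|^{-2}$ on $\partial B_r$ at the cost $O(\delta^2r^{m+2\beta+\tau+1})$. The result is
\[
2(E(u)-E(u^*))=\int_\Omega hv+\frac1{2\gamma}q(v)+O(\delta^2r^{\gamma/2}),
\]
where, in terms of $z=|x|^{1/2}v$ and $t=\log|x|$,
\[
q(v)=\int_{S^2}\bigl(|\nabla_{S^2}z|^2-z_t^2-\omega^2z^2\bigr)\Big|_{t=\log r}.
\]
Now $q(v_Z)=-4\pi\omega^2|Z|^2$. Also $q(v_\xi)=0$, because $2-(m+\frac12)^2-\omega^2=0$. The functions $v_Z$ and $v_\xi$ are orthogonal for $q$. So \eqref{eq:5.2} gives
\[
q(v)=-4\pi\omega^2|Z|^2+O(\delta^2r^{\beta+3/2}).
\]
This proves (i) with $\theta=\gamma/48$.

\emph{Step 4: proof of} (ii). By \eqref{eq:5.1}, a subsequence of $v/\delta$ converges in $L^2(\Omega)$, and locally uniformly on $\overline\Omega\setminus S$, to a function $\psi$. The hypothesis on $h$ gives $(1+\mu)\|\psi\|=1$ and $L\psi+\mu\psi=0$. Since $Z_a=o(\delta)$, the estimate \eqref{eq:5.2} and Lemma~\ref{lem:4.3} show that $\psi$ satisfies \eqref{eq:1.3}.
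\end{proof}

\section{Proof of Proposition~\ref{prop:3}}\label{sec:6}

For a singular steady state $u$ with $n$ singular points, let $\cT$ be the space of sums $w+Y\cdot\nabla u$, where $w\in\cX_0$ and $Y$ is a smooth compactly supported vector field in $\Omega$ which is constant near each singular point. By Lemma~\ref{lem:3.2}\,(iii), $L:\cT\to L^2(\Omega)$ is Fredholm of index $-4n+3n=-n$. By Lemma~\ref{lem:3.2}\,(ii), the solutions of \eqref{eq:1.3} form the kernel of $L+\mu$ in $\cT$. By Lemma~\ref{lem:4.3}, the Wronskians of elements of $\cT$ on small spheres tend to zero, so $L$ is symmetric on $\cT$.

\subsection{First variation of the domain}

Fix a smooth $\Phi_0\in\mathcal D$ and distinct points $a_1^0,\dots,a_n^0$ of $\Omega=\Phi_0(\Omega_0)$. Take cut-off functions $\varphi_j$ with disjoint supports in $\Omega$, equal to $1$ near $a_j^0$. Take a second set $\tilde\varphi_j$ of the same kind, supported in the interior of $\{\varphi_j=1\}$. For $(\Phi,a)$ near $(\Phi_0,a^0)$, the map
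\[
\Psi=\mathrm{id}+\Bigl(1-\sum_j\varphi_j\Bigr)(\Phi\circ\Phi_0^{-1}-\mathrm{id})+\sum_j\varphi_j\,(a_j-a_j^0)
\]
is a diffeomorphism of $\overline\Omega$ onto $\Phi(\overline{\Omega_0})$, and a translation near each $a_j^0$. Countably many such neighborhoods cover all pairs $(\Phi,a)$, so it suffices to work in one of them. Let $\Delta_\Psi$ be the pull-back of $\Delta$, and define
\[
\cG_1(\Phi,a,v)=\Delta_\Psi\bar u+f(\bar u),\qquad\bar u=\sum_j\tilde\varphi_jU^*(\cdot-a_j^0)+v,\quad v\in\cX.
\]
In the power case we extend $f$ as $|u|^p$. Near $a_j^0$ we have $\cG_1=\Delta v+f(U^*+v)-f(U^*)$. Since $|v|\le C\varrho^{1/2}\|v\|_\cX$, the map $\cG_1$ is $C^1$ with values in $L^2(\Omega)$. It is smooth in the exponential case, and on the open set $\{\inf\bar u>0\}$ in the power case. The singular steady states on $\Phi(\Omega_0)$ are the functions $u=\bar u\circ\Psi^{-1}$ given by zeros of $\cG_1$ with $v\in\cX_c$, and $k$ is the boundary value of $v$.

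Consider such a zero, and transport all functions to $\Phi(\Omega_0)$. The derivative of $\cG_1$ in a direction $v$ is $Lv$. Its derivative under a variation $Y$ of $\Psi$ is $-L(Y\cdot\nabla u)$. So the derivative in $(a,v)$ has index $-n$ for $v\in\cX_0$, and index $1-n$ for $v\in\cX_c$.

The full derivative is onto, already for $v\in\cX_0$. Indeed, its range is closed. A function $\chi$ orthogonal to the range solves $L\chi=0$ away from the singular points and vanishes on the boundary. Taking $Y$ supported near the boundary, we get $\int\chi_\nu u_\nu\,Y\cdot\nu=0$. Since $u_\nu<0$ by Hopf's lemma, $\chi_\nu=0$, and $\chi=0$ by unique continuation.

We apply the Sard--Smale theorem. In the power case, the choice $v\in\cX_0$ shows that generically there is no singular steady state with $k=0$. We may therefore assume that $f(k)>0$. The choice $v\in\cX_c$ shows that, for $\Phi$ outside a meager set, every singular steady state has $n=1$ and $D_{(a,v)}\cG_1$ is an isomorphism. By the implicit function theorem and separability, all these states lie on countably many smooth local families $\Phi\mapsto(a(\Phi),v(\Phi))$ along which this derivative is invertible. It remains to show that in each family the degenerate states correspond to a meager set of $\Phi$.

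\subsection{Second variation of the domain}

\emph{Step 1: reduction to a smooth family of eigenfunctions.} We represent $\psi$ by $\psi\circ\Psi=w+\tilde\varphi\,\xi\cdot\nabla\bar u$, where $w\in\cX$, $\xi\in\R^3$ and $\tilde\varphi=\tilde\varphi_1$. Put
\[
\cG_2=(\Delta_\Psi+f'(\bar u)+\mu)w+(\Delta\tilde\varphi+2\nabla\tilde\varphi\cdot\nabla+\mu\tilde\varphi)(\xi\cdot\nabla\bar u).
\]
This is a smooth map of $(\Phi,a,v,\xi,w,\mu)$ into $L^2(\Omega)$. It equals $((L+\mu)\psi)\circ\Psi$ when $\cG_1=0$. Along our family, $L+\mu$ on $\cT$ is thus a smooth family of Fredholm operators of index $-1$.

Consider a point $(\Phi,\mu)$ at which the kernel has dimension $l\ge1$. The Lyapunov--Schmidt reduction gives a smooth $(l+1)\times l$ matrix $B$ such that, nearby, the kernel has dimension $l$ exactly where $B=0$. By symmetry, a non-zero element of the kernel is not in the range, so $\partial_\mu B\ne0$. Hence $\{B=0\}$ is locally a closed subset of a smooth graph $\mu=\mu(\Phi)$. Countably many such pieces cover all pairs $(\Phi,\mu)$ with a non-trivial kernel. It suffices to show that none of them projects onto a set with interior points.

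Suppose that one does. On an open set of $\Phi$, the kernel of $L+\mu(\Phi)$ then has constant dimension $l$, and so it depends smoothly on $\Phi$. Choose a smooth $\Phi$ in this set. We rename $\Phi(\Omega_0)$ as $\Omega$, let $u$ be the steady state, and fix an eigenfunction $\psi\ne0$.

\emph{Step 2: an adjoint solution.} Consider $\cG=(\cG_1,\cG_2)$ on this fixed domain, in the chart centered at $u$. We regard it as a function of $y=(a,v,\xi,w,\mu)$, with no boundary conditions on $v,w\in\cX$. Near $\partial\Omega$ we have $v=u$, $w=\psi$ and
\begin{equation}\label{eq:6.1}
\cG=\bigl(\Delta v+f(v),\ \Delta w+f'(v)w+\mu w\bigr).
\end{equation}
Let $\mathcal Y_0$ be the subspace where $v\in\cX_c$ and $w\in\cX_0$. On $\mathcal Y_0$, the operator $D\cG$ is block triangular. Its first block is invertible. Its second block $(\dot\psi,\dot\mu)\mapsto(L+\mu)\dot\psi+\dot\mu\psi$ has index $0$, and by symmetry its kernel is the eigenspace. So there is a pair $(\zeta,\chi)\in L^2\times L^2$ with $\chi\ne0$ which is orthogonal to $D\cG(\mathcal Y_0)$. We denote the corresponding functional by $\mathcal J$.

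The function $\chi$ solves $(L+\mu)\chi=0$ away from the singular point. Near $\partial\Omega$, both $\chi$ and $\zeta$ are smooth and $L\zeta+f''(u)\psi\chi=0$. Both vanish on $\partial\Omega$. Green's formula gives
\begin{equation}\label{eq:6.2}
\mathcal J(D\cG\,\dot y)=-\int_{\partial\Omega}(\zeta_\nu\dot v+\chi_\nu\dot w)\quad\text{for all }\dot y,\qquad\int_{\partial\Omega}\zeta_\nu=0.
\end{equation}

\emph{Step 3: two identities.} Given $V\in C^\infty(\partial\Omega)$, let $\Omega_\varepsilon$ be the domain with boundary $\{x+\varepsilon V(x)\nu(x)\}$. By Step 1 there are smooth families $u_\varepsilon$, $k_\varepsilon$, $\psi_\varepsilon$, $\mu_\varepsilon$ on $\Omega_\varepsilon$ with $\psi_0=\psi$. By elliptic regularity, $u_\varepsilon$ and $\psi_\varepsilon$ are smooth in $(\varepsilon,x)$ up to the boundary. We extend them smoothly and restrict them to $\Omega$. This gives a path $y_\varepsilon$ whose derivatives at $\varepsilon=0$ satisfy
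\begin{equation}\label{eq:6.3}
D\cG\,\dot y=0,\qquad D\cG\,\ddot y+D^2\cG(\dot y,\dot y)=0.
\end{equation}
Differentiating the boundary conditions, we find on $\partial\Omega$
\begin{align*}
\dot u&=\dot k-Vu_\nu,&\ddot u&=\ddot k-2V\dot u_\nu-V^2u_{\nu\nu},\\
\dot\psi&=-V\psi_\nu,&\ddot\psi&=-2V\dot\psi_\nu-V^2\psi_{\nu\nu}.
\end{align*}
Since $V$ is arbitrary, \eqref{eq:6.2} and the first equation in \eqref{eq:6.3} give
\begin{equation}\label{eq:6.4}
\zeta_\nu u_\nu+\chi_\nu\psi_\nu=0\quad\text{on }\partial\Omega.
\end{equation}
If $\mathsf H$ denotes the sum of the principal curvatures, then $u_{\nu\nu}=-\mathsf Hu_\nu-f(k)$ and $\psi_{\nu\nu}=-\mathsf H\psi_\nu$. So the second equation in \eqref{eq:6.3}, together with \eqref{eq:6.2} and \eqref{eq:6.4}, gives
\begin{equation}\label{eq:6.5}
f(k)\int_{\partial\Omega}\zeta_\nu V^2=2\int_{\partial\Omega}V(\zeta_\nu\dot u_\nu+\chi_\nu\dot\psi_\nu)+\mathcal J\bigl(D^2\cG(\dot y,\dot y)\bigr).
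\end{equation}

\emph{Step 4: oscillating deformations.} Let $b$ be a smooth function supported in a coordinate patch of $\partial\Omega$, and take $V=b\cos(jt_1)$, where $t_1$ is one of the coordinates. As $j\to\infty$, $V\rightharpoonup0$ and $V^2\rightharpoonup b^2/2$ in $L^2(\partial\Omega)$. We show that the right-hand side of \eqref{eq:6.5} tends to zero.

Let $\mathcal P$ denote harmonic extension. Let $\varphi_0$ be a cut-off function equal to $1$ near $\partial\Omega$ and supported where \eqref{eq:6.1} holds. Write $\dot y=y^1+y^2$, where the only non-zero components of $y^1$ are
\[
v=-\varphi_0\mathcal P(u_\nu V),\qquad w=-\varphi_0\mathcal P(\psi_\nu V).
\]
Then $y^2\in\mathcal Y_0$. The two harmonic functions are uniformly bounded, and they tend to zero in $L^2(\Omega)$ and in $C^1_{\rm loc}(\Omega)$. Hence $D\cG\,y^2=-D\cG\,y^1\to0$ in $L^2$, and $y^2\to0$ modulo the eigenspace. We can remove the component in the eigenspace by replacing $\psi_\varepsilon$ with $\psi_\varepsilon-\varepsilon\tilde\psi_\varepsilon$, where $\tilde\psi_\varepsilon$ is a suitable smooth family of eigenfunctions. So we may assume that $y^2\to0$ in norm.

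The second derivative of \eqref{eq:6.1} contains no differential operators. It follows that $D^2\cG(\dot y,\dot y)\to0$ in $L^2$. Moreover, if $\Gamma$ is the Dirichlet-to-Neumann map of $\Delta$, then
\[
\dot u_\nu=-\Gamma(u_\nu V)+o(1),\qquad\dot\psi_\nu=-\Gamma(\psi_\nu V)+o(1)\qquad\text{in }L^2(\partial\Omega).
\]
The operator $\Gamma$ is a self-adjoint pseudodifferential operator of order one. For smooth functions $g_1$ and $g_2$, the double commutator $[[\Gamma,g_1],g_2]$ has order $-1$ and is therefore compact. Thus
\[
2\int_{\partial\Omega}g_1g_2V\,\Gamma V-2\int_{\partial\Omega}g_1V\,\Gamma(g_2V)=\int_{\partial\Omega}V\,[[\Gamma,g_1],g_2]V\to0.
\]
Together with \eqref{eq:6.4}, this shows that
\[
\int_{\partial\Omega}V(\zeta_\nu\dot u_\nu+\chi_\nu\dot\psi_\nu)=-\int_{\partial\Omega}(\zeta_\nu u_\nu+\chi_\nu\psi_\nu)V\,\Gamma V+o(1)=o(1).
\]

Passing to the limit in \eqref{eq:6.5}, we obtain $f(k)\int_{\partial\Omega}\zeta_\nu b^2=0$ for every $b$. Since $f(k)>0$, we have $\zeta_\nu=0$, and then $\chi_\nu\psi_\nu=0$ on $\partial\Omega$ by \eqref{eq:6.4}. But by unique continuation neither $\chi_\nu$ nor $\psi_\nu$ vanishes on an open subset of $\partial\Omega$. This contradiction proves Proposition~\ref{prop:3}.\qed

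\begin{remark}\label{rem:ball}\upshape
Let $\Omega$ be a ball centered at the origin and $u=U^*$. By \eqref{eq:3.5} and separation of variables, $D_{(a,v)}\cG_1$ is injective on $\R^3\times\cX_c$. It has index $0$, so it is invertible. Hence every domain close to the ball has a singular steady state for some $k$ (cf.\ \cite{DD,Re}). For generic domains near the ball, Theorem~\ref{thm:1} therefore covers a boundary value at which a singular steady state exists.
\end{remark}

\end{document}
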